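\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\Sph}{\mathcal S}
\newcommand{\Haus}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ind}{\operatorname{ind}}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\title[The Riemannian Dupin condition and taut sets]
{The Dupin condition in Riemannian manifolds and the analyticity of taut sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
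\begin{abstract}
We prove that, in any complete Riemannian manifold, the Dupin condition on the regular focal locus of a smooth submanifold makes all endpoint energy functionals Morse--Bott. Hence a closed connected submanifold is taut if and only if its normal exponential map has no fold, if and only if its focal set has Hausdorff codimension at least two. Wiesendorf recently obtained the Euclidean case by way of algebraicity. Our proof uses a monotonicity argument and needs no analyticity. We also remove the smoothness hypothesis from the algebraicity theorem for taut submanifolds: every compact connected taut subset of $\R^n$ with finite total \v Cech Betti number is a Nash submanifold. This covers all compact connected taut topological manifolds and ANRs, and extends Kuiper's result in $\R^3$ to every dimension.
\end{abstract}
\maketitle

\section{Introduction and main results}

Tautness is reflected in the singularities of the normal exponential map. Let $f:L\to N$ be a smooth immersion into a complete Riemannian manifold of dimension $n\ge2$, with $\dim L<n$, and let $\eta:\nu L\to N$ be its normal exponential map. A vector $v$ is \emph{focal} of multiplicity $\dim\ker d\eta_v$ if this number is positive, and $\eta(v)$ is then a \emph{focal point}. The focal vectors of multiplicity one form a smooth hypersurface in $\nu L$ \cite{Warner,Hebda}. At such a vector $\eta$ has a fold unless its kernel is tangent to the hypersurface. The absence of folds is the Riemannian form of the Dupin condition:
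\begin{equation}\tag{D}\label{eq:D}
\text{at each focal vector of multiplicity one, $\ker d\eta$ is tangent to the focal hypersurface.}
\end{equation}
Tangency is automatic at regular focal vectors of higher multiplicity \cite{Hebda}. So \eqref{eq:D} amounts to tangency on the regular focal locus, and it imposes nothing where focal points collide.

For $q\in N$, let $E_q$ be the energy on the space of paths from $L$ to $q$. The submanifold is \emph{taut} if $E_q$ is a perfect Morse function for each nonfocal $q$. Homology has coefficients in $\Z_2$ throughout. Ozawa \cite{Ozawa} and Terng--Thorbergsson \cite{TT} showed that tautness makes every $E_q$ Morse--Bott. Wiesendorf proved the converse for closed connected embedded submanifolds \cite[Theorem~2.9]{W1}. What remains is to pass from \eqref{eq:D} to the Morse--Bott property at singular focal vectors.

In Euclidean space, taut submanifolds are Dupin \cite{Pinkall}, and compact embedded proper Dupin hypersurfaces are taut \cite{Thorbergsson}. Wiesendorf \cite{W2} recently settled the Euclidean problem. He showed that a smooth immersion into $\R^n$ satisfying \eqref{eq:D} is locally Nash, and deduced the Morse--Bott property from a criterion for analytic functions. In other ambient spaces a taut submanifold need not be analytic (Section~\ref{sec:scope}). Our first result solves the problem for every smooth ambient metric.

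\begin{maintheorem}\label{thm:A}
For a smooth immersion $f:L\to N$ as above, the following are equivalent.
\begin{enumerate}
\item Condition \eqref{eq:D} holds.
\item The set of focal points has Hausdorff dimension at most $n-2$.
\item The set of focal points has $\Haus^{n-1}$-measure zero.
\item Every $E_q$ is Morse--Bott. That is, each component of each fiber of $\eta$ is a submanifold with tangent spaces $\ker d\eta$.
\end{enumerate}
If $L$ is connected and $f$ is a closed embedding, these conditions are equivalent to tautness.
\end{maintheorem}

Condition \eqref{eq:D} is empty when multiplicity one does not occur. This gives the following statement, which applies in particular to points of $N$.

\begin{corollary}\label{cor:mult}
A closed connected submanifold of a complete Riemannian manifold without focal vectors of multiplicity one is taut.
\end{corollary}

Our second result concerns regularity in Euclidean space. Cecil--Chi--Jensen \cite{CCJ} proved algebraicity for proper Dupin hypersurfaces, Chi \cite{Chi} for taut submanifolds, and Wiesendorf \cite{W2} for all Dupin submanifolds. All three theorems start from a $C^\infty$ submanifold. Tautness, however, makes sense for arbitrary compact sets. Let $\Sph$ be the vector space of functions
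\[
\ell(x)=a|x|^2+\langle b,x\rangle+c\qquad(x\in\R^n).
\]
Following Kuiper \cite{Kuiper}, a nonempty compact connected set $K\subset\R^n$ is \emph{taut} if
\[
\check H_*(K\cap\{\ell\le0\})\longrightarrow\check H_*(K)
\]
is injective for every $\ell\in\Sph$. This notion is M\"obius invariant and agrees with the previous one for smooth submanifolds; see \cite{Cecil}. Kuiper showed that a taut compact ANR in $\R^3$ is a point, a circle, a sphere or a cyclide of Dupin. We know of no earlier regularity theorem for taut sets in higher dimensions.

\begin{maintheorem}\label{thm:B}
Let $K\subset\R^n$ be a compact connected taut set with $\dim\check H_*(K)<\infty$. Then $K$ is a real-analytic, and indeed Nash, submanifold without boundary. This applies in particular to taut compact ANRs and to taut compact topological manifolds.
\end{maintheorem}

The finiteness hypothesis is necessary (Section~\ref{sec:scope}). Combining Theorem~\ref{thm:B} with the finiteness theorem of \cite{W2} for smooth taut submanifolds, we obtain the following dichotomy.

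\begin{corollary}\label{cor:finite}
For each $n$ there is a finite list of taut Nash submanifolds of $\R^n$ with the following property. Every compact connected taut subset of $\R^n$ either has infinite total Betti number or is Nash isotopic, through taut submanifolds, to a member of the list.
\end{corollary}

Section~\ref{sec:folds} proves a local statement on families of functions, from which Theorem~\ref{thm:A} is derived in Section~\ref{sec:riem}. The new implication is (3)$\Rightarrow$(4). The implication (1)$\Rightarrow$(2) is a known use of the Morse--Sard--Federer theorem; compare \cite{AG,BP}. Theorem~\ref{thm:B} is proved in three stages: $K$ is a $C^{1,1}$ manifold (Section~\ref{sec:reach}), it is $C^2$ (Section~\ref{sec:C2}), and it is analytic (Section~\ref{sec:analytic}). Along the way we use Kuiper's method of top sets, Simon's blow-up scheme for Schauder estimates \cite{Simon}, Chi's observation that spherical curvature surfaces are stable \cite{Chi}, and the transport of jets along curvature surfaces from \cite{CCJ,W2}. The last section discusses the scope of the results.

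\section{Families of functions without folds}\label{sec:folds}

The idea is to follow a local minimum along a path of parameters which avoids the caustic and makes the function convex. The path is chosen so that the minimum cannot escape.

\begin{lemma}\label{lem:family}
Let $F(y,q)$ be smooth near the origin of $\R^k\times\R^n$, with $F_y=0$ and $F_{yy}=0$ at the origin. Assume that
\begin{enumerate}
\item[(i)] $F_{yq}(0,0):\R^n\to\R^k$ is surjective;
\item[(ii)] $F_{yyq}(0,0)v$ is definite for some $v\in\ker F_{yq}(0,0)$;
\item[(iii)] the set $\mathcal K$ of those $q$ for which $F(\cdot,q)$ has a degenerate critical point satisfies $\Haus^{n-1}(\mathcal K)=0$.
\end{enumerate}
Then $F(\cdot,0)$ is constant near $0$.
\end{lemma}

\begin{proof}
We may take the form in (ii) to be positive. The pair $(-F,-v)$ satisfies the same hypotheses, so it suffices to show $F(0,0)\le F(a,0)$ for small $a$.

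Let $V_a(q)$ be the orthogonal projection of $v$ onto $\ker F_{yq}(a,q)$. It is smooth in $(a,q)$ by (i). Put
\[
G(y,q)=\bigl(F_q(y,q)-F_q(a,q)\bigr)V_a(q).
\]
For every $q$, both $G$ and $G_y$ vanish at $y=a$. The same therefore holds for $G_qV_a$. By (ii) there are $\rho,c,C>0$ such that
\begin{equation}\label{eq:G}
G_{yy}\ge2cI,\qquad c|y-a|^2\le G\le C|y-a|^2,\qquad |G_qV_a|\le CG
\end{equation}
for $|a|,|y|,|q|\le\rho$. Along an integral curve $q(s)$ of $V_a$ we have
\begin{equation}\label{eq:mono}
\frac{\partial}{\partial s}\bigl(F(y,q(s))-F(a,q(s))\bigr)=G(y,q(s)).
\end{equation}
Put $s_0=\rho/(2|v|)$, and choose $\rho_1\le\rho/2$ with $F_{yy}\ge-cs_0I$ for $|y|,|q|\le\rho_1$. If $|q(0)|<\rho_1$, then \eqref{eq:G} and \eqref{eq:mono} show that $F(\cdot,q(s_0))$ is convex on the ball $B_{\rho_1}$. Finally choose $\delta>0$ with $\delta+2\delta(Ce^{Cs_0}/c)^{1/2}<\rho_1$.

\emph{Claim.} If $|a|,|b|<\delta$, $|q_0|<\rho_1$, and $b$ is a nondegenerate local minimum of $F(\cdot,q_0)$, then $F(b,q_0)\le F(a,q_0)$.

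The initial points whose $V_a$-trajectories meet $\mathcal K$ within time $s_0$ lie in a smooth image of a subset of $\mathcal K\times[0,s_0]$. By (iii) they form a null set. Since $b$ persists when $q_0$ is perturbed, we may assume that the trajectory $q(s)$ starting at $q_0$ avoids $\mathcal K$. Continue $b$ to a curve $y(s)$ of nondegenerate local minima of $F(\cdot,q(s))$. Then $F_{yy}\dot y=-G_y$, and so
\[
\frac d{ds}G(y(s),q(s))=-\langle G_y,F_{yy}^{-1}G_y\rangle+G_qV_a\le C\,G(y(s),q(s)).
\]
By Gronwall's inequality and the choice of $\delta$, the curve $y(s)$ stays in a compact subset of $B_{\rho_1}$. It never meets a degenerate critical point, so it continues up to $s_0$.

The function $h(s)=F(y(s),q(s))-F(a,q(s))$ has derivative $G\ge0$ by \eqref{eq:mono}. Convexity gives $h(s_0)\le0$. Hence $h(0)\le0$, which is the claim.

Now let $q_\eps$ be the point at time $\eps>0$ on the $V_0$-trajectory of the origin. By \eqref{eq:G} and \eqref{eq:mono} with $a=0$, the point $y=0$ is a nondegenerate local minimum of $F(\cdot,q_\eps)$. The claim gives $F(0,q_\eps)\le F(a,q_\eps)$ for all $|a|<\delta$. Let $\eps\to0$.
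\end{proof}

\section{Morse--Bott regularity in Riemannian manifolds}\label{sec:riem}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
(1)$\Rightarrow$(2). On the hypersurface of focal vectors of multiplicity one, $\eta$ has constant rank $n-2$ by \eqref{eq:D}. At all other focal vectors $d\eta$ has rank at most $n-2$. For a smooth map, the image of the set where the rank is at most $r$ has Hausdorff dimension at most $r$ \cite[3.4.3]{GMT}. This gives (2), and (2) implies (3).

(3)$\Rightarrow$(4). Let $v_0$ be focal of multiplicity $k$, and put $\gamma(t)=\eta(tv_0)$ and $q_0=\gamma(1)$. Fix a fine subdivision of $[0,1]$. Let $\mathcal E(x,q)=\frac12\int_0^1|\dot c|^2$, where $c$ is the broken geodesic from $L$ to $q$ whose initial point and vertices are recorded by $x$. Near the point corresponding to $\gamma$, the set $\{\mathcal E_x=0\}$ is a neighborhood of $v_0$ in $\nu L$, and its projection to $q$ is $\eta$. The kernel of $\mathcal E_{xx}$ corresponds to $\ker d\eta$. At $v_0$ it consists of the $L$-Jacobi fields $J$ along $\gamma$ with $J(1)=0$.

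Since $\dot\gamma(1)\ne0$, we can translate the $x$-coordinates by a function of $q$ so that, for $s$ near $1$, the vector $sv_0$ corresponds to $(0,\gamma(s))$. Split $x=(y,z)$, with the $y$-space equal to the kernel at $v_0$. Solve $\mathcal E_z=0$ for $z=z(y,q)$, and put
\[
F(y,q)=\mathcal E(y,z(y,q),q).
\]
Then $F_y$ and $F_{yy}$ vanish at $(0,q_0)$. We check the hypotheses of Lemma~\ref{lem:family} there.

Degenerate critical points of $F(\cdot,q)$ correspond to focal vectors over $q$, so (iii) follows from (3). By the first variation formula, $F_{yq}(J,w)=\langle J'(1),w\rangle$. Since $J\mapsto J'(1)$ is injective, (i) holds. Differentiating $F_y(0,\gamma(s))=0$ shows that $v=\dot\gamma(1)$ lies in $\ker F_{yq}$.

For (ii), let $I_s$ be the index form of $\gamma|_{[0,s]}$. Then
\[
F_{yy}(0,\gamma(s))(J,J)=s\,I_s(J_s,J_s),
\]
where $J_s$ is a family of fields tangent to $L$ at $0$, with $J_s(s)=0$ and $J_1=J$. Because $J$ lies in the kernel of $I_1$, the derivative at $s=1$ does not depend on the family. For a smooth family, integration by parts and $\partial_sJ_s(1)=-J'(1)$ give the value
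\[
|J'(1)|^2+2\langle\partial_sJ_s(1),J'(1)\rangle=-|J'(1)|^2 .
\]
Thus $F_{yyq}v$ is negative definite.

By the lemma, $F(\cdot,q_0)$ is constant near $0$. So near $v_0$ the fiber $\eta^{-1}(q_0)$ is the $k$-dimensional graph $z=z(y,q_0)$, which is tangent to $\ker d\eta_{v_0}$. This proves (4).

(4)$\Rightarrow$(1). The fiber through a focal vector of multiplicity one is a curve of focal vectors tangent to the kernel.

For closed connected embedded submanifolds, (4) is equivalent to tautness by \cite[Theorem~2.9]{W1}.
\end{proof}

\section{From taut sets to manifolds}\label{sec:reach}

We now turn to Theorem~\ref{thm:B}. The following form of Kuiper's top set argument will be used twice.

\begin{lemma}\label{lem:faces}
Let $X\subset\R^p$ be compact, with every point extreme in the convex hull of $X$. Let $\ell$ be an affine function that is nonnegative on $X$ and whose zero set $X_0\subset X$ has at least two points. Then $X_0$ contains a topological sphere $\Sigma$, chosen in terms of $X_0$ alone, with the following property. For every neighborhood $U$ of $\Sigma$ there are affine functions $\ell'$ arbitrarily close to $\ell$ with $\ell'<0$ on $\Sigma$ and $\ell'>0$ on $X\setminus U$.
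\end{lemma}

\begin{proof}
If the convex hull of $X_i$ has a proper exposed face of positive dimension, let $X_{i+1}$ be the part of $X_i$ in that face. This process stops at a set $\Sigma=X_r$. All proper exposed faces of its convex hull are points, and no relative interior point is extreme. Hence $\Sigma$ is the relative boundary of its convex hull, a topological sphere.

Put $X_{-1}=X$ and $\ell_{-1}=\ell$. For $0\le i<r$ let $\ell_i$ be affine and nonnegative on $X_i$, with zero set $X_{i+1}$ there. The constant $-1$ has the required signs on $X_r$. If $\ell''$ has them on $X_{i+1}$, then by compactness $\ell_i+\eps\ell''$ has them on $X_i$ for small $\eps>0$.
\end{proof}

\begin{proposition}\label{prop:C11}
A set $K$ as in Theorem~\ref{thm:B} is a point or a $C^{1,1}$ submanifold without boundary. In singular homology,
\begin{equation}\label{eq:inj}
H_*(K\cap\{\ell<0\})\longrightarrow H_*(K)\quad\text{is injective for all }\ell\in\Sph.
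\end{equation}
\end{proposition}

\begin{proof}
We first show that, for some $\rho>0$, the set $K\cap B$ has trivial reduced \v Cech homology for each closed ball $B$ of radius at most $\rho$ that meets $K$. Suppose not. Since $\check H_*(K)$ is a finite set, a single nonzero reduced class then comes from $K\cap B$ for all balls $B$ centered at some point $p\in K$. By tautness its preimages are unique, hence compatible. By continuity of \v Cech homology it comes from $\{p\}$, which is absurd.

Suppose a point $q$ with $\dist(q,K)<\rho$ has two nearest points in $K$. Apply Lemma~\ref{lem:faces} to $X=\{(x,|x|^2):x\in K\}$ and $\ell=|x-q|^2-\dist(q,K)^2$. The inclusion of $\Sigma$ into each of its neighborhoods then factors through an acyclic set $K\cap B$. This is impossible, since a topological sphere is a neighborhood retract. Thus $K$ has positive reach.

We use the following properties of such sets \cite[Section~4]{Federer}, \cite[Theorem~7.5]{RZ}.
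\begin{itemize}
\item $K$ is a neighborhood retract, and $K\cap B_r(x)$ is contractible for $x\in K$ and small closed balls $B_r(x)$.
\item The tangent cone $T_x$ is convex. Moreover $\dist(x+w,K)=o(|w|)$ for $w\in T_x$, and $\dist(y-x,T_x)=o(|y-x|)$ for $y\in K$.
\item If $d=\dim K$, the set $K_{\rm reg}$ where $T_x$ is a linear subspace of dimension $d$ is nonempty, open in $K$, and a $C^{1,1}$ submanifold.
\end{itemize}
Since $K$ is an ANR, \eqref{eq:inj} follows from tautness, because a singular cycle in $\{\ell<0\}$ lies in some $\{\ell\le-\delta\}$.

Assume $d\ge1$, and let $x\notin K_{\rm reg}$. Then $\tilde H_{d-1}(T_x\setminus0)=0$. For small $r$, the nearest point projections give maps
\[
K\cap B_r(x)\setminus x\longrightarrow (T_x\setminus0)\cap B_r(0)\longrightarrow K\cap B_{2r}(x)\setminus x
\]
which, after translation, move $y$ by $o(|y-x|)$. Their composition is homotopic to the inclusion, by projecting straight segments to $K$. The reduced homology in degree $d-1$ of both outer spaces is $H_d(K,K\setminus x)$, so this group vanishes.

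Take $p\in K_{\rm reg}$. By \eqref{eq:inj} for $\ell=-|x-p|^2$, some $z\in H_d(K)$ is nonzero in $H_d(K,K\setminus p)$. The set of points where $z$ is locally nonzero is closed. It lies in the manifold $K_{\rm reg}$ by the preceding paragraph, so it is also open. As $K$ is connected, $K=K_{\rm reg}$.
\end{proof}

\section{Continuity of the second fundamental form}\label{sec:C2}

In this section $M\subset\R^n$ is a compact connected taut $C^{1,1}$ submanifold of dimension $m\ge1$.

\subsection{Links}
We need a local consequence of tautness that survives limits. A continuous function $F$ on a convex open subset of $\R^m$ \emph{has a link} if, for some $c$, there are reduced singular cycles $\alpha\subset\{F<c\}$ and $\alpha'\subset\{F>c\}$ with linking number one. A link persists under uniformly small perturbations of $F$.

No $\ell\in\Sph$ has a link in a chart of $M$. Indeed, $\alpha$ bounds in the chart. By \eqref{eq:inj} it bounds in $M\cap\{\ell<c\}$, which is disjoint from $\alpha'$. Since $\alpha'$ also bounds in the chart, the linking number is zero.

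Links can be \emph{suspended}. Let $\R^m=Y\oplus Z_-\oplus Z_+$, and let $D_\pm\subset Z_\pm$ be balls about $0$. If $\partial\Gamma$ and $\partial\Gamma'$ are linked in $Y$, then
\begin{equation}\label{eq:susp}
\partial(\Gamma\times D_-)\quad\text{and}\quad\partial(\Gamma'\times D_+)\quad\text{are linked in }\R^m,
\end{equation}
because the first cycle meets $\Gamma'\times D_+$ exactly in $\partial\Gamma\cap\Gamma'$.

\begin{lemma}[Liouville theorem]\label{lem:liouville}
Let $v:\R^j\to\R$ be continuous. Suppose that $v-P$ has no link for any $P=a|y|^2+\langle b,y\rangle+c$. Then $v$ is a polynomial of degree at most two.
\end{lemma}

\begin{proof}
We first note the following.
\begin{enumerate}
\item[($*$)] If $\min_{\bar O}(v-P)<\min_{\partial O}(v-P)$ for some ball $O$, then $v-P$ is bounded below.
\end{enumerate}
Otherwise a minimum point in $O$, together with a lower point outside $O$, would be linked with $\partial O$. The hypothesis of $(*)$ holds for $a\ll0$. The same reasoning applies to $-v$, so $a^*=\liminf_{|y|\to\infty}v/|y|^2$ is finite.

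For $a<a^*$ the function $v-P$ has a unique minimum point. If not, apply Lemma~\ref{lem:faces} to $\{(y,|y|^2,v(y)):|y|\le R\}$ with $R$ large. The sphere $\Sigma$ projects to a topological sphere in $\R^j$, which is linked with some cycle $\alpha'$ by Alexander duality. Enlarge $R$ so that the ball contains $\alpha'$. The function $\ell'$ is a positive multiple of some $v-P'$, and it can be chosen negative on the sphere and positive on $\alpha'$. This is a link.

A continuous superlinear function all of whose linear perturbations have a unique minimum point equals its convex envelope. Letting $a\nearrow a^*$, we see that $w=v-a^*|y|^2$ is convex.

Suppose that $w-\langle b,y\rangle$ tends to $+\infty$ for some $b$. For small $\eps>0$, the function $w-\langle b,y\rangle-\eps|y|^2$ then satisfies the hypothesis of $(*)$. But it is unbounded below by the definition of $a^*$. Hence no such $b$ exists, and the domain of the convex conjugate of $w$ has empty interior. That domain therefore lies in a hyperplane $\{\langle b,e\rangle=\kappa\}$ with $|e|=1$, and $w(y+se)=w(y)+\kappa s$. Thus
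\[
v(y'+se)=v'(y')+a^*s^2+\kappa s\qquad(y'\perp e).
\]
If some $v'-P'$ had a link, we could assume that the leading coefficient $a$ of $P'$ differs from $a^*$. Suspension over a long interval would give a link for $v'-P'+(a^*-a)s^2$, contrary to the hypothesis on $v$. The lemma follows by induction on $j$.
\end{proof}

\subsection{The blow-up argument}
There are $\rho,\Lambda>0$ such that, near each $p\in M$, the manifold is the graph of a map $u_p$ on $B_\rho\subset T_pM$ with $u_p(0)=0$, $Du_p(0)=0$ and $\operatorname{Lip}(Du_p)\le\Lambda$. Let $h$ be a component of $u_p$, and put $\phi=\frac12(|y|^2+|u_p|^2)$. Linear combinations of $h$, $\phi$ and affine functions of $y$ are restrictions of elements of $\Sph$. Almost everywhere $D^2\phi=I+O(|y|^2)$, so we may take $\phi$ to be uniformly convex. We write $h_x$ and $\phi_x$ for these functions minus their first order Taylor polynomials at $x$.

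\begin{lemma}\label{lem:eigen}
Let $Du_p$ be differentiable at $x$, and let $\lambda_1\le\dots\le\lambda_m$ be the eigenvalues of $D^2h(x)$ relative to $D^2\phi(x)$. Let $A$ be symmetric with eigenvalues $\mu_1\le\dots\le\mu_m$. Suppose that $\bar B_r(x)\subset B_\rho$ and
\[
\Bigl|\frac{h_x(y)}{\phi_x(y)}-\langle A\omega,\omega\rangle\Bigr|\le\eps
\quad\text{for }\ \frac r2\le|y-x|\le r,\quad \omega=\frac{y-x}{|y-x|}.
\]
Then $|\lambda_i-\mu_i|\le2m\eps$ for all $i$.
\end{lemma}

\begin{proof}
Put $\lambda_0=-\infty$ and $F_t=h_x-t\phi_x$. Suppose that $0\le k<m$ and $\lambda_k<t<\lambda_{k+1}-2\eps$. Choose small complementary discs $D_-$ and $D_+$ centered at $x$, of dimensions $k$ and $m-k$, with $F_t<0$ on $D_-\setminus x$ and $F_{t+2\eps}>0$ on $D_+\setminus x$. By \eqref{eq:inj}, $D_-$ can be completed to a $k$-cycle in $M$ by adding a chain in $\{F_t<0\}$.

Subdividing this cycle, we obtain a chain $\Gamma\subset B_r(x)$ containing $D_-$ whose boundary lies in the part of the annulus where $F_t<0$. So $\partial\Gamma$ lies in the part $W$ of the annulus where $\langle A\omega,\omega\rangle<t+\eps$. On $W$ we have $F_{t+2\eps}<0$. Moreover $W\simeq S^{k'-1}$, where $k'$ is the number of $\mu_i$ below $t+\eps$.

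If $k'\ne k$, a chain in $W$ closes $\Gamma$ to a reduced cycle. (For $k=0$ we add a point of $W$.) This cycle lies in $\{F_{t+2\eps}\le0\}$ and meets $D_+$ only at $x$, transversally. It forms a link with $\partial D_+$, which is impossible. So $k'=k$.

It follows that $\mu_{k+1}\ge\lambda_{k+1}-\eps$ whenever $\lambda_{k+1}-\lambda_k>2\eps$. Given $i$, take the largest such $k<i$. Then $\mu_i\ge\mu_{k+1}\ge\lambda_i-2m\eps$. The opposite inequality follows by considering $-h$.
\end{proof}

\begin{proposition}\label{prop:C2}
The manifold $M$ is of class $C^2$.
\end{proposition}

\begin{proof}
Put $\|w\|_r=\sup_{B_r}(r^{-2}|w|+r^{-1}|Dw|)$. Let $e(p,r)$ be the infimum of $\|u_p-Q\|_r$ over polynomial maps $Q$ of degree at most two, and set
\[
\theta(r)=\sup\{s^{-1/2}e(p,s):p\in M,\ r\le s\le\rho\}.
\]
If $\theta$ is bounded, comparison of best approximations on dyadic scales gives $Q_p$ with $|u_p-Q_p|\le C|y|^{5/2}$, uniformly in $p$. In a fixed chart, the graphing function then has second order Taylor expansions with uniform remainder, and so is $C^{2,1/2}$.

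Suppose that $\theta$ is unbounded. Choose $p_j$ and $r_j\to0$ with $r_j^{-1/2}e(p_j,r_j)\ge\frac12\theta(r_j)\to\infty$. Put $\eps_j=r_j^{1/2}\theta(r_j)$, so that $r_j^2=o(\eps_j)$. Let $Q_j$ be a best approximation of $u_{p_j}$ on $B_{r_j}$, and define
\[
v_j(y)=\frac{(u_{p_j}-Q_j)(r_jy)}{\eps_jr_j^2}.
\]
By this choice and dyadic comparison,
\begin{equation}\label{eq:growth}
\inf_Q\|v_j-Q\|_1\ge\tfrac12,\qquad \|v_j\|_R\le CR^{1/2}\quad(1\le R\le\rho/r_j).
\end{equation}
We show that a subsequence converges in $C^1_{\rm loc}$ to a polynomial map of degree at most two, contradicting the first inequality. We may treat one component at a time. Denote this component of $u_{p_j}$ by $h_j$, keep the name $v_j$ for its rescaling, and let $A_j$ be the Hessian of the same component of $Q_j$. The $A_j$ are bounded.

\emph{Compactness.} Fix $R$. For almost every $x\in B_{Rr_j}$, \eqref{eq:growth} and $D^2\phi=I+O(r_j^2)$ give the hypothesis of Lemma~\ref{lem:eigen} with $r=r_j$, $A=A_j$ and $\eps=C_R\eps_j$. Summing over the eigenvalues, we obtain $|\Delta h_j-\operatorname{tr}A_j|\le C_R'\eps_j$. Thus $\Delta v_j$ is bounded on $B_R$. By interior elliptic estimates, a subsequence of $v_j$ converges in $C^1_{\rm loc}$ to a function $v$ of growth $O(|y|^{5/2})$.

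\emph{The limit.} Rotating by a convergent sequence of rotations, assume that $A_j$ is diagonal with increasing entries. Pass to a subsequence along which the differences of consecutive entries, divided by $\eps_j$, converge in $[0,\infty]$. The infinite limits divide the coordinates into blocks. Fix a block $Y$, and let $Z_-$ and $Z_+$ be the sums of the earlier and later blocks. Let $\mu_j$ be the first entry of $A_j$ on $Y$. Then $N_j=(A_j-\mu_jI)/\eps_j$ converges on $Y$ to some $A_Y$, and tends to $\pm\infty$ on $Z_\pm$.

Fix $z_0\in Z_-\oplus Z_+$ and $P=a|y|^2+\langle b,y\rangle+c$ on $Y$. Rescale $h_j-(\mu_j+2a\eps_j)\phi$ in the same way as $v_j$, and add a suitable affine function. The result has no link, and locally uniformly it has the form
\[
F_j(y,z_0+z)=v(y,z_0+z)+\tfrac12\langle A_Yy,y\rangle-P(y)+\tfrac12\langle(N_j-2aI)z,z\rangle+o(1).
\]
Suppose that $v(\cdot,z_0)+\frac12\langle A_Y\cdot,\cdot\rangle-P$ had a link on $Y$. Choose $D_\pm$ so small that the strict inequalities on its two cycles persist for $z\in D_\pm$. On $\partial D_\pm$ the last quadratic term tends to $\pm\infty$. So \eqref{eq:susp} would be a link for $F_j$ when $j$ is large.

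By Lemma~\ref{lem:liouville}, $v(\cdot,z_0)$ is therefore a polynomial of degree at most two. Thus $v$ has degree at most two in each coordinate separately, and it is a polynomial by interpolation. Its growth bounds its total degree by two.
\end{proof}

\subsection{Critical manifolds}
We can now prove Ozawa's theorem \cite{Ozawa} in this regularity. A $C^2$ function is called Morse--Bott if the components of its critical set are $C^1$ submanifolds whose tangent spaces are the kernels of the Hessian. For such a critical manifold $C$, write $\pi(C)$ for $t^{\ind C}$ times its Poincar\'e polynomial.

\begin{lemma}\label{lem:ozawa}
Every $\ell\in\Sph$ is Morse--Bott on $M$, and its critical manifolds are taut. The sum of the $\pi(C)$ is the Poincar\'e polynomial of $M$.
\end{lemma}

\begin{proof}
Let $x$ be critical, with $\ell(x)=0$. Choose coordinates $(y,z_-,z_+)$ adapted to the null, negative and positive spaces of the Hessian. For small $\eps\ge0$, let $z_\eps(y)$ be the critical point in $z$ of $F_\eps=\ell+\eps|\cdot-x|^2$, and let $g_\eps(y)$ be its critical value. There are $c,\delta>0$ such that, for all small $y$ and $\eps$,
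\[
\pm\bigl(F_\eps(y,z_\eps(y)+z_\pm)-g_\eps(y)\bigr)\ge c|z_\pm|^2\qquad(|z_\pm|\le\delta).
\]
Suppose that $g_0(a)<0$ for some $a$ so small that $|g_0|<c\delta^2/2$ on $\{|y|\le|a|\}$. For small $\eps>0$ we still have $g_\eps(a)<0$, while $0$ is a nondegenerate minimum of $g_\eps$ with value $0$. The pair $\{0,a\}$ and a small sphere about $0$ form a link for $g_\eps$. Suspension along $z_\eps$, with discs of radius $\delta$, gives a link for $F_\eps$, which is impossible. So $g_0\ge0$ near $0$, and by symmetry $g_0=0$. This is the Morse--Bott property. The formula for the $\pi(C)$ follows from \eqref{eq:inj}.

Let $C$ be a critical manifold with $\ell|_C=0$. Embed small negative and positive disc bundles $D_\pm\to C$ in $M$, so that $\pm\ell\ge c|z|^2$ on $D_\pm$. Let $\ell'\in\Sph$, and let $\alpha$ be a cycle in $C\cap\{\ell'<-\delta\}$ which bounds a chain $\Gamma$ in $C$. For small $\eps>0$, the function $\ell+\eps\ell'$ is negative on the cycle $\hat\alpha=\partial(D_-|_\Gamma)$ when $\ell'$ is replaced by $\ell'+\delta$. The same function is positive on the compact set
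\[
T=\partial D_+\cup D_+|_{C\cap\{\ell'\ge0\}},
\]
where $\ell'$ has its original meaning. By \eqref{eq:inj}, $\hat\alpha$ bounds in $M\setminus T$. Intersection with the closed submanifold $D_+\setminus T$ of $M\setminus T$ sends $\hat\alpha$ to $\alpha$. So $\alpha$ bounds in $D_+\setminus T\simeq C\cap\{\ell'<0\}$. Thus \eqref{eq:inj} holds for $C$, and $C$ is taut by continuity of \v Cech homology.
\end{proof}

\section{Analyticity}\label{sec:analytic}

We prove Theorem~\ref{thm:B} by induction on $n$. For $n=1$ the set $K$ is a point by Proposition~\ref{prop:C11}. In this section a \emph{taut manifold} is a compact connected taut $C^2$ submanifold $N\subset\R^n$ of positive dimension. We use three facts about them.

\smallskip
(a) \emph{Every critical manifold $C\ne N$ of an $\ell\in\Sph$ is analytic.} It lies in a level set of $\ell$. So it is a point, a hypersphere, or M\"obius equivalent to a taut subset of $\R^{n-1}$, and the induction hypothesis applies.

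(b) \emph{If all shape operators at one point are multiples of the identity, then $N$ is a round sphere.} Each corresponding curvature sphere contains $N$ by the Morse--Bott property, and these spheres intersect in a sphere or plane of dimension $\dim N$. The hypothesis holds when the total Betti number of $N$ is two, since no critical point of intermediate index can then occur.

(c) Let $S$ be a nondegenerate critical manifold of a $C^2$ function. For any $C^1$-close Morse--Bott function, the sum of $\pi(S')$ over its critical manifolds near $S$ is at least $\pi(S)$, coefficient by coefficient. This is the stability of Gromoll--Meyer pairs together with the Morse--Bott inequalities \cite[Chapter~I]{Chang}.

\smallskip
By Sections~\ref{sec:reach} and~\ref{sec:C2}, we may assume that $K$ is a taut manifold. If its codimension is at least two, a small tube about $K$ is a connected $C^2$ hypersurface \cite{Foote}. Its total Betti number and the number of critical points of a generic distance function are both doubled, so it is taut \cite{Pinkall}. If the tube is analytic, so is $K$, because the normal projection is then an analytic map of constant rank. It therefore suffices to treat a taut hypersurface $M$, of dimension $m=n-1$, which is not a round sphere.

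A \emph{leaf} of a taut manifold $N$ is a pair $(S,\ell)$, where $S$ is a critical manifold of $\ell|_N$ that is a round sphere of positive dimension. We allow $S=N$. At a critical point of $\ell$, let $\Delta_\ell$ be the absolute value of the product of the nonzero eigenvalues of the Hessian.

\subsection{The regular locus}
Let $\nu$ and $A$ be the unit normal and the shape operator of $M$. Let $\G$ be the open dense set where the principal multiplicities are locally constant, and let $\Omega$ be the open set where $M$ is analytic. Put
\[
\ell_{x,t}(y)=\langle y-x,\nu(x)\rangle-\tfrac t2|y-x|^2 .
\]
This function has a critical point on $M$ at $x$, with Hessian $A-tI$.

\begin{lemma}\label{lem:regular}
\begin{enumerate}
\item We have $\G\subset\Omega$, and the curvature surfaces through points of $\G$ are contained in leaves.
\item If a leaf $(S,\ell)$ of $M$ meets $\Omega$, then $S\subset\Omega$. Near any great circle of $S$, the hypersurface has an analytic parametrization
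\begin{equation}\label{eq:param}
X(w,\theta)=c(w)+a(w)\cos\theta+b(w)\sin\theta\qquad(w\in\R^{m-1}).
\end{equation}
The great circle is $w=0$, and along it the Jacobian of $X$ is a constant multiple of $1/\Delta_\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that a principal curvature $\lambda$ has constant multiplicity $d$ on an open set where $M$ is $C^{r+1}$, with $r\ge1$. We show that $\lambda$ and its eigendistribution $E$ are $C^r$.

Put $\sigma(x)=\ell_{x,\lambda(x)}\in\Sph$, and let $S_x$ be the $d$-dimensional critical manifold of $\sigma(x)$ through $x$. Along $S_x$ the gradient of $\sigma(x)$ is the unit normal, so $\sigma$ is locally constant on $S_x$. For $y$ near $x$, the implicit function theorem places the nearby critical points of $\sigma(y)$ on a $d$-dimensional graph close to $S_x$. The manifold $S_y$ fills this graph.

Take $x'\in S_x$ near $x$ with $x'\ne x$, and a slice $T\subset M$ through $x'$ tangent to $E(x')^\perp$. Each $\ell$ near $\sigma(x)$ has a unique critical point $p(\ell)$ on $T$ near $x'$, which is a $C^r$ function of $\ell$. Put $\chi(\ell)=\ell(p(\ell))$. Since $S_y$ meets $T$,
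\[
\chi(\ell_{y,\lambda(y)})=0,\qquad\text{while}\qquad \partial_t\chi(\ell_{y,t})=-\tfrac12|p-y|^2\ne0 .
\]
Hence $\lambda$ and $\sigma$ are $C^r$, and so is the point $p(\sigma(y))$ of $S_y$. For $v\in T_xM$,
\begin{equation}\label{eq:dsigma}
d\sigma_x(v)=\langle\,\cdot-x,(\lambda I-A)v\rangle-\tfrac12d\lambda(v)\,|\cdot-x|^2 .
\end{equation}
Thus $\sigma$ has constant rank $m-d$, and the space $\R\sigma\oplus\operatorname{im}d\sigma$ is locally constant along $S_x$. Its elements vanish on $S_x$ near $x$, and their gradients at $x$ span a space of dimension $n-d$. So $S_x$ contains an open piece of a $d$-sphere or $d$-plane. Being compact and analytic by (a), it is a round sphere. Using $d+2$ slices, we find $d+2$ affinely independent points of $S_y$ which are $C^r$ functions of $y$. Hence $E$ is $C^r$.

On $\G$ this applies to every principal curvature. So $A$ is $C^r$ and $M$ is $C^{r+2}$ there. By iteration $\G$ is a smooth Dupin hypersurface, hence analytic by \cite{CCJ,W2}. This proves (1).

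For (2), let $d=\dim S$. By (c) and Lemma~\ref{lem:ozawa}, the critical manifolds near $S$ of a function close to $\ell$ contribute exactly $t^{\ind S}(1+t^d)$. One of positive dimension is therefore a round $d$-sphere, by (b). So the principal curvature of $S$ has constant multiplicity near $S$.

The leaves through a transversal slice at a point of $\Omega$ depend analytically on the slice parameter $w'$. Parametrize them by similarities $\omega\mapsto X(w',\omega)$ of the unit sphere $S^d$, analytically in $w'$. The quadratic form $|b|^2-4ac$ on $\Sph$ is translation invariant, and by \eqref{eq:dsigma} its value on $d\sigma(v)$ is $|(\lambda I-A)v|^2$. Since $\sigma\circ X$ does not depend on $\omega$, neither does the Gram matrix of the vectors $(\lambda I-A)\partial_{w'_i}X$. So along $S$ the Jacobian of $X$ is a nonzero multiple of $1/\Delta_\ell$, and $X$ is an analytic parametrization of a neighborhood of $S$. Writing
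\[
\omega=\bigl(\sqrt{1-|s|^2}\cos\theta,\ \sqrt{1-|s|^2}\sin\theta,\ s\bigr),\qquad w=(w',s),
\]
we obtain \eqref{eq:param}.
\end{proof}

\subsection{Leaves near a singular point}
Near a collision of principal curvatures, $\Delta$ tends to zero. The next two lemmas produce leaves along which it does so at a uniform rate.

\begin{lemma}\label{lem:lift}
Let $N$ be a taut manifold with analytic locus $\Omega_N$, and let $C\ne N$ be a critical manifold of $f\in\Sph$. Let $(S,\ell)$ be a leaf of $C$ that meets $\Omega_N$. For small $\eps>0$ there are leaves $(S_\eps,f+\eps\ell_\eps)$ of $N$ such that $S_\eps\to S$ and
\[
\eps^{\dim S-\dim C}\,\Delta_{f+\eps\ell_\eps}\longrightarrow\Delta_f\,\Delta_{\ell|_C},
\]
uniformly over compact subsets of $S\cap\Omega_N$.
\end{lemma}

\begin{proof}
Let $\ell_\eps\to\ell$, and let $C'$ be any critical manifold of $f$. Near $C'$, slice $N$ by the fibers of the nearest point projection to $C'$. On each slice, $f+\eps\ell_\eps$ has a unique critical point, at distance $O(\eps)$ from $C'$. Its critical value defines a $C^2$ function $g_\eps$ on $C'$. The critical manifolds of $g_\eps$ correspond to those of $f+\eps\ell_\eps$ near $C'$, with indices shifted by $\ind C'$. The derivatives of $f$ in the directions of $C'$ are $o(\dist(\cdot,C'))$, so
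\[
\eps^{-1}\bigl(g_\eps-f(C')\bigr)\longrightarrow\ell|_{C'}\quad\text{in }C^1 .
\]
Over compact subsets of $C'\cap\Omega_N$ the convergence holds in $C^2$. At critical points there, the Hessian eigenvalues of $f+\eps\ell_\eps$ therefore fall into two groups. One converges to the nonzero eigenvalues for $f$. The other, divided by $\eps$, converges to the eigenvalues for $\ell|_{C'}$.

Fix $x\in S\cap\Omega_N$, and put $d=\dim S$. Let $x_\eps$ be the critical point of $f+\eps\ell$ on the slice through $x$. At $x_\eps$, the differential and $d$ of the Hessian eigenvalues are $O(\eps^2)$. Add a linear function and a multiple of $|\cdot-x_\eps|^2$, both $O(\eps^2)$, to make $x_\eps$ a degenerate critical point. This defines $\ell_\eps$. Let $S_\eps$ be the critical manifold through $x_\eps$; it has positive dimension.

Apply (c) on every $C'$. Near each critical manifold $S'$ of $\ell|_{C'}$, the critical manifolds of $f+\eps\ell_\eps$ contribute at least $t^{\ind C'}\pi(S')$. By Lemma~\ref{lem:ozawa}, applied to each $C'$ and to $N$, these lower bounds add up to the Poincar\'e polynomial of $N$. So they are all equalities. In particular $S_\eps$ has Poincar\'e polynomial $1+t^d$, and it is a round $d$-sphere by (b).

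Near $x$, the $C^2$ convergence places the critical points on a $d$-dimensional graph converging to $S$, which $S_\eps$ fills. Hence $S_\eps\to S$. The limit of $\Delta$ follows from the description of the eigenvalues.
\end{proof}

\begin{lemma}\label{lem:good}
Let $N$ be an analytic taut manifold, $y\in N$, and $H\subset T_yN$ a hyperplane. There are leaves $(S_i,\ell_i)$ of $N$ converging to a round sphere $S\ni y$ with $T_yS\not\subset H$, such that the ratios $\max_{S_i}\Delta_{\ell_i}/\min_{S_i}\Delta_{\ell_i}$ are bounded.
\end{lemma}

\begin{proof}
We use induction on $\dim N$. If $N$ is a round sphere, take the leaf $(N,0)$. Otherwise, by (b), some shape operator at $y$ has at least two eigenspaces, and one of them is not contained in $H$. It is the tangent space of a critical manifold $C\ne N$ of some $f\in\Sph$. Apply the induction hypothesis to $C$ and $H\cap T_yC$, and lift the resulting leaves by Lemma~\ref{lem:lift}. Since $\Delta_f$ is continuous and positive on $C$, a diagonal sequence has the required properties.
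\end{proof}

\subsection{Continuation across the singular locus}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Suppose that $\Omega\ne M$. The set $\Omega$ is nonempty and $M$ is connected. So in some chart, where $M$ is the graph of a function $u$ with bounded gradient, there is an open ball $D\subset\Omega$ with a boundary point $y\notin\Omega$. We identify points of the graph with points of the chart.

\emph{Step 1: $u|_D$ extends analytically to a neighborhood of $y$.} Some principal space at $y$ is not tangent to $\partial D$. Let $C$ be the corresponding critical manifold, which is an analytic taut manifold. Lemma~\ref{lem:good}, applied to $C$, gives leaves of $C$ converging to a sphere $S$ that crosses $\partial D$ transversally at $y$. Choose a great circle $\gamma(\theta)$ of $S$ and $\delta>0$ such that $\gamma(0)=y$ and $\gamma((0,2\delta])\subset D$.

Let $0<\theta_0<\delta$. Lift a sufficiently late member of this sequence by Lemma~\ref{lem:lift}. We obtain a leaf of $M$ and a great circle $\gamma'$ in it, within distance $\theta_0$ of $\gamma$, with the following properties:
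\begin{itemize}
\item $\gamma'([\theta_0,2\delta])\subset D$, and $\Delta$ varies by at most a factor $\kappa$ on this arc;
\item $\gamma'([\delta,2\delta])$ lies in a compact set $D_0\subset D$.
\end{itemize}
Here $\kappa$ and $D_0$ do not depend on $\theta_0$.

Take the parametrization \eqref{eq:param} along $\gamma'$, and let $J(w,\theta)$ be the Jacobian determinant of its projection to the chart. By Lemma~\ref{lem:regular}, $|J(0,\theta)|$ varies on $[\theta_0,2\delta]$ by a factor independent of $\theta_0$. The function $J$ and the cofactors of the Jacobian matrix are trigonometric polynomials in $\theta$ of degree at most $m$, and $u\circ X$ has degree at most one. By the chain rule and induction on $|\alpha|$,
\[
(\partial^\alpha u)(\gamma'(\theta))=\frac{N_\alpha(\theta)}{J(0,\theta)^{2|\alpha|}}\qquad(\theta_0\le\theta\le2\delta),
\]
where $N_\alpha$ is a trigonometric polynomial of degree at most $2m|\alpha|+1$.

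By the Remez inequality, a trigonometric polynomial of degree $k$ is bounded everywhere by $B^k$ times its maximum on $[\delta,2\delta]$, with $B=B(\delta)$. Since $u$ is analytic near $D_0$, it follows that
\[
|\partial^\alpha u(\gamma'(\theta_0))|\le B_1^{|\alpha|+1}\max_{D_0}|\partial^\alpha u|\le B_2^{|\alpha|+1}\alpha!,
\]
with constants independent of $\theta_0$. The Taylor series of $u$ at $\gamma'(\theta_0)$ thus converges on a ball $V$ whose radius is independent of $\theta_0$. For small $\theta_0$ this ball contains $y$. The sum $\tilde u$ of the series agrees with $u$ on $V\cap D$.

\emph{Step 2: $u=\tilde u$ on $V$.} Let $O$ be the interior of $\{u=\tilde u\}$. It is nonempty, and by the identity theorem it is closed in $\Omega\cap V$.

Kurdyka and Paunescu \cite{KP} proved that an analytic family of symmetric matrices becomes locally analytically diagonalizable after a locally finite sequence of blow-ups with smooth centers. Such a sequence is an isomorphism outside a closed subanalytic set of codimension at least two. So there is a connected open dense set $V'\subset V$ on which the graph of $\tilde u$ locally has an analytic frame $e_1,\dots,e_m$ of principal vector fields.

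Consider an integral curve of $e_i$ starting in $O\cap\G$. Initially it lies in a leaf $S$ of $M$. As an analytic curve in the graph of $\tilde u$, it remains in the sphere $S$. A first point at which it left $O$ would lie on both graphs and in $S$. That point would belong to $\Omega$ by Lemma~\ref{lem:regular}, and hence to $O$. So the curve stays in $O$.

Since $O\cap\G$ is dense in $O$, the set $\bar O\cap V'$ is invariant under the local flows of all the $e_i$. It is therefore open and closed in $V'$. Hence $u=\tilde u$ on $V$, and $y\in\Omega$, a contradiction.

Thus $M$ is analytic, and so is $K$. A smooth taut submanifold is Dupin \cite{Pinkall}, hence locally Nash \cite{W2}. As $K$ is compact, it is a Nash submanifold.
\end{proof}

\section{Examples and scope}\label{sec:scope}

Analyticity cannot be added to the conclusions of Theorem~\ref{thm:A}. A small compactly supported perturbation of a totally geodesic hypersurface in hyperbolic space has principal curvatures in $(-1,1)$. It has no focal points and is taut, but it need not be analytic. Embeddedness is needed for the last assertion of Theorem~\ref{thm:A}, as a multiply covered plane circle shows.

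The finiteness hypothesis in Theorem~\ref{thm:B} cannot be dropped. Remove from $S^2$ a family of open round discs with disjoint closures and dense union. The remaining set is Kuiper's limit Swiss cheese \cite{Kuiper}. It is taut, has infinite first Betti number, and is not a manifold.

The two theorems remove different hypotheses. Theorem~\ref{thm:A} assumes smoothness, and Theorem~\ref{thm:B} assumes tautness, which is a global condition. We do not prove that a Euclidean immersion satisfying \eqref{eq:D} and only of class $C^3$ is analytic. Nor does Corollary~\ref{cor:finite} give an explicit bound for Betti numbers. Whether the value $2^m$, attained by the taut tori of \cite{W2}, is the largest total Betti number of a taut $m$-manifold is not decided here.

\end{document}
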